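\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\def\l{\lambda}\def\e{\varepsilon}\def\pa{\partial}\def\s{\sigma}\def\th{\theta}\def\ls{\lesssim}
\def\N{\mathcal N}\def\V{\mathcal V}\def\U{\mathcal U}\def\X{\mathcal X}\def\OO{\mathcal O}
\def\K{\mathcal K}\def\T{\mathcal T}\def\SS{\mathcal S}\def\D{\mathcal D}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fc{\mathfrak c}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}\def\osc{\operatorname{osc}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.\ }

\title[Rigidity and instability for Schr\"odinger maps]{Rigidity and rotational instability of blow up for the equivariant energy critical Schr\"odinger map}
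\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $1$-equivariant Schr\"odinger maps from $\mathbb R^2$ to $\mathbb S^2$ with $\dot H^1\cap\dot H^3$ regularity and energy close to that of the ground state. We prove that every finite time blow up solution concentrates either at the speed $(T-t)/|\log(T-t)|^2$ found by Merle, Rapha\"el and Rodnianski, or faster by a power of $T-t$. Near any solution of the first kind, the data which blow up at a nearby time form a topological hypersurface. On its two sides the bubble stops concentrating, turns by an angle close to $\pi$ or $-\pi$, and expands again.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}

The Schr\"odinger map equation
\be\label{sm}
\pa_tu=u\wedge\Delta u,\qquad u(0)=u_0,\qquad u(t,\cdot):\mathbb R^2\to\mathbb S^2,
\ee
conserves the scale invariant energy $E(u)=\int|\nabla u|^2$. Let $(r,\phi)$ be polar coordinates and $\mathsf R=e_3\wedge$. We denote by $\Sigma$ the set of finite energy maps $u=e^{\phi\mathsf R}v(r)$ with $v(0)=e_3$ and $v(\infty)=-e_3$. On $\Sigma$ the minimum of $E$ is $8\pi$. It is attained at the rotations and dilations of the ground state, whose profile is
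$$Q(r)=\Big(\frac{2r}{1+r^2},\,0,\,\frac{1-r^2}{1+r^2}\Big).$$

Fix a nonzero smooth $\chi_0\ge0$, supported in $[\frac12,2]$, with $\chi_0(1/r)=\chi_0(r)$. A map of $\Sigma$ with energy close to $8\pi$ has a scale $\l$ and a phase $\Theta$, defined by
\be\label{scale}
\int_0^\infty v_3(\l r)\chi_0(r)\frac{dr}r=0,\qquad \Theta=\arg(v_1+iv_2)(\l),
\ee
and $v$ is close to $e^{\Theta\mathsf R}Q(\cdot/\l)$. The solution of \eqref{sm} has a finite life span $T$ exactly when $\l(t)\to0$ as $t\uparrow T<\infty$.

We work in the class $\X$ of maps in $\Sigma$ with $E(u)<8\pi+\e_0$ and with $\dot H^1\cap\dot H^3$ regularity, measured in the Coulomb gauge (section \ref{secmod}). Here $\e_0$ is a small universal constant. The class contains every map of $\Sigma$ below this energy with $\nabla u\in H^2$.

\subsection{On blow up near the ground state}

There is no finite time blow up near the harmonic maps of equivariance degree $k\ge2$, see \cite{GKT,GNT,BPT}. For $k=1$, Bejenaru and Tataru \cite{BT} proved that $Q$ is unstable in $\dot H^1$ and stable in a stronger norm. Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth solutions, with data arbitrarily close to $Q$ in $\dot H^1$, such that $\Theta(t)$ converges and
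\be\label{mrr}
\l(t)=(\kappa+o(1))\frac{T-t}{|\log(T-t)|^2},\qquad\kappa>0 .
\ee
Their data have codimension one in a weak sense: one parameter is selected by a shooting argument. Perelman \cite{P} then obtained $\dot H^1\cap\dot H^3$ solutions with $\l=(T-t)^{p}$ for every $p>\frac32$. Recently Jendrej, Xu, Yuan and Zhao \cite{JXYZ} obtained smooth solutions with $\l\sim(T-t)^n|\log(T-t)|^{-2n/(2n-1)}$ for every integer $n\ge1$.

These are all constructions, and they leave two questions open. The first is which speeds can occur. The general bound of \cite{GKT} is $\l\ls\sqrt{T-t}$. The second is what happens to the neighbours of a blow up solution. The modulation equations of \cite{MRR}, and the formal and numerical study of van den Berg and Williams \cite{BW}, predict that a generic perturbation escapes blow up through a fast rotation by $\pi$; see also \cite[Remark 1.6]{K2}.

Related results are known for other models. For the self-dual Chern--Simons--Schr\"odinger equation, Kim \cite{K1} proved rigidity of the blow up speed, and Kim and Kwon \cite{KK} constructed one parameter families which display the rotation. Blow up speeds for the Calogero--Moser equation are classified in \cite{JKKK}.

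\subsection{Statement of the results}

\begin{theorem}[Rigidity of the blow up speed]\label{th1}
Let $u_0\in\X$ and assume that the solution of \eqref{sm} blows up at a finite time $T$. Then one of the following holds as $t\uparrow T$.

\noindent{\rm(i) Slow blow up:} there are $\kappa>0$ and $\Theta^*\in\mathbb R$ such that $\Theta(t)\to\Theta^*$ and
$$\l(t)=\kappa\,\frac{T-t}{|\log(T-t)|^2}\left(1+O\Big(\frac{\log|\log(T-t)|}{|\log(T-t)|}\Big)\right).$$
\noindent{\rm(ii) Fast blow up:} $\l(t)\ls(T-t)^{1+\frac1{200}}$.
\end{theorem}

\begin{theorem}[Blow up hypersurface and rotational instability]\label{th2}
Let $u_0\in\X$ generate a slow blow up solution with parameters $T,\kappa,\Theta^*$, and let $\eta>0$. There are $\tau\in(0,\eta)$, a neighbourhood $\OO$ of $u_0$ in $\X$, and continuous functions $t_\times,d:\OO\to\mathbb R$ with the following properties.

\noindent{\rm(i) Coordinates:} $t_\times$ and $d$ are the last two components of a homeomorphism from $\OO$ onto an open subset of $\D\times\mathbb R^2$, where $\D$ is a Hilbert space.

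\noindent{\rm(ii) Blow up:} if $d=0$, the solution blows up at the time $t_\times<T+\tau$, and the blow up is slow.

\noindent{\rm(iii) Rotation:} if $d\ne0$, the solution exists on $[0,T+\tau]$ and
$$\Theta(T+\tau)-\Theta(T-\tau)=\pi\operatorname{sign}d+O(\eta).$$
In both cases, as long as the solution exists and $|t-T|\le\tau$,
\be\label{law}
\l(t)e^{-i\Theta(t)}=-e^{-i\Theta^*}(1+O(\eta))\left[\frac{\kappa\,(t-t_\times)}{\log^2(|t-t_\times|+|d|)}+i\,d\right].
\ee
\end{theorem}

{\it Comments on the results}

{\it 1. Universality.} No assumption is made on the shape of the data, their decay, or the monotonicity of $\l$. Every blow up solution in $\X$ satisfies $\l\ls(T-t)|\log(T-t)|^{-2}$, and this bound is attained by the solutions of \cite{MRR}. The solutions of \cite{P}, and those of \cite{JXYZ} with $n\ge2$, are fast.

{\it 2. Codimension one.} Theorem \ref{th2} applies to the solutions of \cite{MRR}. Near each of them, the data which blow up before $T+\tau$ are exactly the hypersurface $\{d=0\}$, which is nowhere dense. In particular these solutions are unstable. Formula \eqref{law} follows the neighbouring solutions through the bounce, uniformly as $d\to0$.

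{\it 3. What is not proved.} We do not classify the fast solutions or prove that they are unstable, so we do not obtain global existence for generic data. The exponent $1+\frac1{200}$ is not optimized. By \cite{P} it cannot be raised above $\frac32$ in $\X$. The hypersurface is only shown to be topological.

\medskip
{\bf Notations.} For radial functions, $\|\cdot\|_p$ and $(\cdot,\cdot)$ refer to the measure $r\,dr$. We set $\rho=r^2$, so that $\Delta=4\pa_\rho\rho\pa_\rho$. The cut-off $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and $\chi_R=\chi(\cdot/R)$. Sums over scales are dyadic. For two maps or two solutions, $\delta f=f-f'$. Finally
$$L(\tau)=|\log\tau|,\qquad\beta=0.499,\qquad\alpha=0.01 .$$

\subsection{Strategy of the proof}

We use neither an approximate solution nor high order energies. Such energies degenerate when $\l$ comes close to zero without vanishing, and this may happen many times.

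\step1{A critical estimate} In the Coulomb gauge \cite{CSU,GKT,BT} the map is described by a small field $q\in L^2$ and a complex parameter $z$ with $|z|=\l$. The field solves a Schr\"odinger equation with a repulsive potential at scale $\l(t)$. Following an idea of Soffer \cite{So}, we use a bounded function of the dilation generator as a Morawetz multiplier. This gives Strichartz bounds for an arbitrary function $\l(t)$.

\step2{A subcritical estimate} The free wave $(t-t')^{-1}e^{i\rho/4(t-t')}$ crosses the origin at time $t'$. Localizing in $t'$ is therefore a Fourier multiplier in $\rho$ which commutes with the free flow. At low frequency the potential is logarithmically weak. These two facts give a Morrey type bound, uniformly up to the blow up time.

\step3{The reduced equation} We then show that, in an averaged sense,
$$\dot z(t)\log\frac{\tau}{\l(t)^2}\approx G(t,\tau)\approx f-\int^t\frac{\dot z(s)\,ds}{t-s-i\tau},$$
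where $G$ is a mean value of $iq$ at the scale $r\sim\sqrt\tau$ and $f$ is locally constant. A nonlocal equation of this type was used by D\'avila, del Pino and Wei \cite{DPW} to construct blow up for the harmonic map heat flow. Here it is derived for every solution.

\step4{Passing near zero} Either $G$ is polynomially small, or $G\approx\ell/|\log\tau|$ and $z$ moves along an almost straight line. The line hits the origin (blow up) or misses it (rotation by $\pm\pi$). A difference estimate shows that the miss distance is a coordinate.

\medskip
Section 2 sets up the gauge. Steps 1 and 2 are carried out in section 3, and step 3 in section 4. Theorem \ref{th1} is proved in section 5 and Theorem \ref{th2} in section 6. The appendices contain the reconstruction of the map from $(q,z)$ and the Morawetz estimate.

\section{The 1-equivariant flow in the Coulomb gauge}

\subsection{The gauge}

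Let $e(t,r)\in T_v\mathbb S^2$ be the unit field which is parallel in $r$ and tends to $e_1$ at infinity. The frame $(e,v\wedge e)$ identifies $T_v\mathbb S^2$ with $\mathbb C$, and the covariant derivatives become $\pa_r$ and $\pa_t+iA_0$. Let $\nu$, $q-\nu/r$ and $\psi$ be the coordinates of $e_3-v_3v$, $v_r$ and $v_t$. Then $|\nu|^2+v_3^2=1$, $E=8\pi+2\pi\|q\|_2^2$, and
\be\label{ode}
\nu_r=v_3\Big(\frac\nu r-q\Big),\qquad\pa_rv_3=\re(\bar\nu q)-\frac{|\nu|^2}r .
\ee
In particular $\e=\|q\|_2$ is small and conserved. Equation \eqref{sm} gives
\be\label{time}
\begin{gathered}
\psi=i\Big(q_r+\frac{1+v_3}rq\Big),\qquad q_t+iA_0q=\psi_r-\frac{v_3}r\psi,\\
\nu_t=-v_3\psi-iA_0\nu,\qquad\pa_tv_3=\re(\bar\nu\psi).
\end{gathered}
\ee
Set $b=\frac12|q|^2-\frac1r\re(\bar\nu q)$ and $a=2\int_r^\infty b\,\frac{ds}s$. The curvature identity reads $\pa_rA_0=\im(\bar\psi(q-\nu/r))=-b_r-2b/r$, so $A_0=a-b$. Hence
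\be\label{nls}
iq_t+\Delta q-V_\l q=F:=\V q,\qquad V_\l=\frac{4\l^2}{r^2(r^2+\l^2)},
\ee
$$\V=\U-\tfrac12|q|^2,\qquad\U=\frac2{r^2}\big(v_3-Q_3(r/\l)\big)+a .$$
The operator $H=-\Delta+V_\l$ annihilates $J(r/\l)$, where $J(y)=(1+y^{-2})\log(1+y^2)-1$.

\subsection{Modulation and local theory}\label{secmod}

We define $z\in\mathbb C^*$ by
\be\label{defz}
|z|=\l,\qquad\arg z=\arg\int\nu(\l r)\chi_0(r)\frac{dr}r .
\ee
If $q=0$, then $\nu$ equals $\nu_z=2zr/(r^2+\l^2)$. A small $q\in L^2$ and any $z\in\mathbb C^*$ determine a unique map: one solves \eqref{ode} and then integrates the frame, as in \cite{GKT,BT}.

Let $\D=\{q:e^{2i\phi}q\in H^2(\mathbb R^2)\}$. We define $\X$ by the conditions $q\in\D$ and $E<8\pi+\e_0$, and give it the topology of $(q,z)\in\D\times\mathbb C^*$. If $\nabla u\in H^2$, then $\psi$ and $\psi_r-v_3\psi/r$ are in $L^2$, so $q\in\D$. By Rellich's inequality, $q\in\D$ implies $q/r^2\in L^2$ and $q\in H^2(\mathbb R^2)$.

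We use the following local theory (\cite[Theorem 1.4 and Corollary 1.5]{GKT}, see also \cite{Sh}). For energy close to $8\pi$ there is a unique maximal solution in $C([0,T),\Sigma)$. It conserves the energy and depends continuously on the data, and $T<\infty$ if and only if $\liminf\l(t)=0$ at a finite time.

We also use the usual persistence of regularity for the semilinear equation \eqref{nls}, which comes from the linear equation satisfied by $q_t$. For data in $\X$ we have $q\in C([0,T),\D)\cap C^1([0,T),L^2)$, and for $t<T$ the flow at time $t$ is a homeomorphism between neighbourhoods in $\X$.

We measure $q$ near the bubble by
$$n(R)=\|q\|_{L^2(r\le R)},\qquad Y_1=\sum_{R\ge\l}\frac{\l\,n(R)}{R^2},\qquad Y(f)=\sup_{R\ge\l}\frac{\|f\|_{L^2(r\le R)}}{R\,\log^{1/2}(2R/\l)},$$
and we set $\N=Y(q)+\|q\|_4^2$. Let
$$\omega=\frac\l{\l^2+r^2},\qquad h[f](r)=\int_0^{3\max(r,\l)}\frac{|f(s)|\,s\,ds}{(r+s)^2}.$$
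Schur's test and the Cauchy--Schwarz inequality give
\be\label{hardy}
\begin{gathered}
\|h[f]\|_4\ls\|f\|_4,\qquad\|\omega f\|_2+\|\omega h[f]\|_2\ls Y(f),\\
r\,h[f]\ls\|f\|_{L^2(s\le3\max(r,\l))}.
\end{gathered}
\ee
The next lemma is proved in Appendix A.

\begin{lemma}[Reconstruction]\label{rec}
We have $|\nu-\nu_z|\ls r\,h[q]$, $|\U|\ls r^{-2}$ and
\be\label{pot}
\|\V\|_2+\|\U\|_2+\|r\pa_r\U\|_2+\|A_0\|_2\ls\N .
\ee
For two maps with $|\delta z|\le\l/10$,
\be\label{dnu}
|\delta(\nu-\nu_z)|\ls r\,h[\delta q]+\frac{|\delta z|}\l\,r\,h[|q|+|q'|],
\ee
\be\label{dpot}
\|\delta\V\|_2+\|\delta A_0\|_2\ls Y(\delta q)+(\|q\|_4+\|q'\|_4)\|\delta q\|_4+\frac{|\delta z|}\l(\N+\N').
\ee
\end{lemma}

\begin{lemma}[Modulation equations]\label{mod}
We have $|\dot z|\ls Y_1\ls\min(Y(q),\e/\l)$. For $R\ge3\l$, the mean value $z_R=-\frac12\int\chi_R'\,r\nu\,dr$ satisfies $|z_R-z|\ls\l^3R^{-2}+R\,n(6R)$ and
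$$\dot z_R=\tfrac i2(q,\Delta\chi_R)+\mathcal E_R,\qquad|\mathcal E_R|\ls\N\sup_{[R,2R]}|\nu|\ls\N\Big(\frac\l R+n(6R)\Big).$$
\end{lemma}

\begin{proof}
Differentiate \eqref{scale} and \eqref{defz} using \eqref{time}, and integrate $q_r$ by parts. This gives $|\dot z|\ls\l^{-1}n(2\l)+\l\sup_{r\sim\l}|a|$. Since $\|\nu/r\|_2\ls1$, we have $\sup_{r\sim\l}|a|\ls\sum_{R\ge\l}R^{-2}n(R)$. The bound on $z_R-z$ follows from Lemma \ref{rec} and \eqref{hardy}.

Finally write $\nu_t=iq_r-i(1+v_3)(q_r+v_3q/r)-iA_0\nu$, where $1+v_3\ls|\nu|^2$ for $r\ge R$. The first term gives $\frac i2(q,\Delta\chi_R)$. After an integration by parts, the others give
\be\label{ER}
|\mathcal E_R|\ls\frac1R\int_R^{2R}|\nu|\Big(\frac{|\nu||q|}r+|q|^2+|A_0|\Big)r\,dr,
\ee
and we conclude by \eqref{hardy} and \eqref{pot}.
\end{proof}

In particular $\l^2$ is Lipschitz with constant $O(\e)$. Thus $\l(t)\to0$ at a finite blow up time.

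\section{Dispersive bounds up to the blow up time}

\subsection{The critical estimate}

With $x=\log r$ and $D_x=-i\pa_x$, let
$$N(f)^2=\int r^2V_\l|f|^2dx+\big\|D_x\langle D_x\rangle^{-1}f\big\|^2_{L^2(dx)} .$$
Let $Y^*(F)=\sum_{k\ge0}(1+k)^{1/2}2^k\l\|F\|_{L^2(\mathcal A_k)}$, where $\mathcal A_0=\{r\le\l\}$ and $\mathcal A_k=\{2^{k-1}\l<r\le2^k\l\}$. Then $|(F,f)|\ls Y^*(F)Y(f)$. On a time interval $I$ we set
$$\|f\|_S=\|f\|_{L^\infty L^2}+\|f\|_{L^4L^4}+\|N(f)\|_{L^2},\qquad S^*=L^1L^2+L^{4/3}L^{4/3}+L^2Y^* .$$

\begin{proposition}[Morawetz and Strichartz bounds]\label{lin}
We have $Y(f)\ls N(f)$. Let $\l$ be any positive continuous function on $I$, and let $if_t+\Delta f-V_\l f=F$, with $f,f_r,f/r\in L^\infty_{loc}L^2$. Then for $t_0\in I$ and $R>0$,
$$\|f\|_S+\big(R^{-1/2}+|I|^{1/4}R^{-1}\big)^{-1}\|f\|_{L^4L^\infty(r\ge R)}\ls\|f(t_0)\|_2+\|F\|_{S^*},$$
with a universal constant.
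\end{proposition}

The proof is in Appendix B. For \eqref{nls}, \eqref{pot} gives $\|F\|_{L^{4/3}L^{4/3}}\ls\|q\|_S^2+\|q\|_S^3$. A continuity argument then yields, on the whole life span,
\be\label{crit}
\|q\|_S+\|\N\|_{L^2}\ls\e .
\ee
Since $|F|\ls|q|^3+r^{-2}|q|$, we also get on bounded time intervals
\be\label{far}
\iint_{r\ge R}|F|\,r\,dr\,dt\ls R^{-1/2},\qquad R\ge1 .
\ee

\subsection{The subcritical estimate}

Let $K$ be a large constant and
$$j=\chi_{K\l}\frac{J(r/\l)}{J(K)}+1-\chi_{K\l},\qquad W_\pm=ij_t\pm(\Delta j-V_\l j).$$
Then
\be\label{jq}
(i\pa_t+\Delta)(jq)=jF+\SS,\qquad\SS=W_-q+8\pa_\rho(\rho j_\rho q).
\ee
The function $\Delta j-V_\l j$ vanishes for $r\le K\l$. It is $O((K\l)^{-2}/\log K)$ for $r\sim K\l$, and it equals $-V_\l$ for $r\ge2K\l$. Also $|j_t|\ls\e\l^{-2}{\bf 1}_{r\le2K\l}$. Therefore
\be\label{mu}
Y^*(W_\pm)+\|\rho j_\rho\|_\infty\ls\mu:=(\log K)^{-1/2}+K^3\e .
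\ee
We choose $K$ large and then $\e_0$ small, so that $\mu$ and $K^4\e$ are small.

We now view functions as functions of $\rho\in\mathbb R$, with $q=V_\l=0$ and $j=1$ for $\rho<0$. We write $\delta_yf=f(\cdot-y)-f$, and $\hat f(k)$ for the Fourier transform in $\rho$. A pair $(t,\tau)$ is {\it admissible} if $\tau\ge K^4\l(t)^2$. With $I=[t-\tau,t]\cap[0,T)$, let
$$m(t,\tau)=\sup_{|y|\le\tau}\big(\|\delta_yq\|_{L^\infty(I,L^2)}+\|\delta_yq\|_{L^4(I,L^4)}\big)+\|Y(q)\|_{L^2(I)}.$$

\begin{proposition}[Morrey bound]\label{morrey}
For all admissible pairs, $m(t,\tau)\ls C_0\tau^\beta$. The constant $C_0\ge1$ depends only on upper bounds for $\|q(0)\|_\D$ and $|\log\l(0)|$.
\end{proposition}

\begin{proof}
Fix $T'<T$, and let $\fm$ be the supremum of $\tau^{-\beta}m(t,\tau)$ over admissible pairs with $t\le T'$. It is finite by \eqref{crit}, because admissible $\tau$ are bounded below. We prove $\fm\ls C_0+\mu\fm$. By \eqref{crit} it suffices to consider an admissible $(t_0,\tau)$ with $\tau\le1$. For $t\le t_0$ let $\s(t)=\tau+t_0-t$. As $\l^2$ is $O(\e)$-Lipschitz, $(t,\s)$ is admissible for every $\s\ge\s(t)$.

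\step1{Consequences of the definition of $\fm$} Let $\s\ge\tau$ and $I_\s=[t_0-\s,t_0]\cap[0,T)$. On $I_\s$, $1-j$ is supported in $0\le\rho\ls\s$. Moreover $|q|=|\delta_\s q|$ for $0<\rho<\s$. Summing over dyadic scales,
\be\label{m1}
\|q\min(1,\s/\rho)\|_{L^\infty(I_\s,L^2)\cap L^4(I_\s,L^4)}\ls\fm\s^\beta,
\ee
\be\label{m2}
\|\widehat{jq}(t)\|_{L^2(|k|\ge1/\s)}\ls\fm\s^\beta,\qquad t\in I_\s .
\ee
We claim that for $|y|\ls\s$ and $t\in I_\s$,
\be\label{m3}
\|\delta_y(jF)(t)\|_1\ls\N(t)\,\fm\s^\beta,\qquad\|\delta_y(jF)\|_{L^{4/3}(I_\s,L^{4/3})}\ls\e\,\fm\s^\beta .
\ee
For $|\rho|\ls\s$, we estimate both terms of the difference by \eqref{pot} and \eqref{m1}. For $\rho\gg\s$, $\delta_yF$ is bounded by $|\delta_yq|$ times translates of $|\U|+|q|^2$, plus $|q|\s/\rho$ times a local mean of $|\rho\,\U_\rho|$. Then \eqref{pot}, \eqref{crit} and \eqref{m1} give \eqref{m3}.

\step2{Localization in the arrival time} Let $\zeta(t)=\chi(|t-t_0|/2\tau)$. Let $\T=\zeta(t)+\K$ be the Fourier multiplier with symbol $\zeta(t-\frac1{4k})$. On the Fourier side $i\pa_t+\Delta$ is $i(\pa_t-4k^2\pa_k-4k)$, so it commutes with $\T$. Put
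$$g=\K(jq),\qquad w=\zeta q+jg .$$
By \eqref{jq}, $(i\pa_t+\Delta)g=\K(jF+\SS)-i\zeta'jq$, and so
\be\label{eqw}
(i\pa_t+\Delta-V_\l)w=j\T(jF)+(1-j^2)(\zeta F+i\zeta'q)+j\K\SS+W_+g+8\rho j_\rho g_\rho .
\ee
On $\rho>0$ we can apply Proposition \ref{lin}. On $\rho<0$, \eqref{eqw} is the time reversed free radial equation, and we use the usual $L^\infty L^2\cap L^4L^4$ Strichartz estimate.

Let $p$ be the symbol of $\K$. If $t_0-t\le8\tau$, then $|p|\ls\langle\tau k\rangle^{-1}$. The symbol of $\T$ vanishes near $k=0$, so in this case
\be\label{ker}
\T f=\int\mathsf k_t(y)\,\delta_yf\,dy,\qquad|\mathsf k_t(y)|\ls\tau^{-1}\langle y/\tau\rangle^{-3}.
\ee
If $t_0-t\ge8\tau$, then $\zeta(t)=0$, and $p$ is bounded and supported in an interval of length $O(\tau/\s^2)$ on which $|k|\sim1/\s$, with $\s=\s(t)$. In both cases $\|p\|_2\ls\tau^{1/2}/\s$, and
\be\label{Kb}
\|\K f\|_2\ls\frac{\tau^{1/2}}\s\|f\|_1,\qquad\|\K\pa_\rho f\|_2\ls\frac{\tau^{1/2}}{\s^{3/2}}\|f\|_2\ \text{ if }f=0\text{ for }|\rho|\gg\s .
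\ee
Using \eqref{m2} at all scales larger than $\s$, and $\beta<\frac12$, we also get
\be\label{gb}
\|g\|_\infty+\s^{1/2}\|g_\rho\|_{L^2(|\rho|\ls\s)}\ls\frac{\tau^{1/2}}\s\,\fm\s^\beta .
\ee

\step3{The source terms} On each time block $\{\s(t)\sim\s\}$, every term on the right of \eqref{eqw} has $S^*$ norm $\ls\mu(\tau/\s)^{1/2}\fm\s^\beta$:
\begin{itemize}
\item For $\T(jF)$ and $\s\sim\tau$, use $L^{4/3}L^{4/3}$, \eqref{ker} and \eqref{m3}. For larger $\s$, use $L^1L^2$, the inequality $2|\widehat{jF}(k)|\le\|\delta_{\pi/k}(jF)\|_1$, and \eqref{m3}.
\item For $(1-j^2)\zeta F$, use $L^{4/3}L^{4/3}$ and \eqref{m1}.
\item For $(1-j^2)\zeta'q$, use $L^1L^2$ and $n(2K\l)\ls\mu\sqrt\tau\,Y(q)$.
\item For $\K\SS$, use $L^1L^2$ and \eqref{Kb}, with $\|W_-q\|_1\ls\mu Y(q)$ and $\|\rho j_\rho q\|_2\ls\mu\fm\s^\beta$.
\item For $W_+g$ use $L^2Y^*$, and for $\rho j_\rho g_\rho$ use $L^1L^2$, with \eqref{mu} and \eqref{gb}.
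\end{itemize}
These bounds sum to $O(\mu\fm\tau^\beta)$.

At $t=0$ we have $w=j\T(jq)+\zeta(1-j^2)q$. The function $f_0(t')=[e^{it'\Delta}jq(0)](0)$ is bounded because $jq(0)\in H^2$, and $\widehat{jq}(0,-1/4t')=4it'f_0(t')$. Hence $\|\T(jq)(0)\|_2^2\sim\int\zeta^2|f_0|^2\ls C_0^2\tau$. The second term is also $O(C_0\tau^{1/2})$ in $L^2$. We conclude that
$$\|w\|_{S([0,t_0])}\ls\fn\,\tau^\beta,\qquad\fn=C_0+\mu\fm .$$

\step4{Conclusion} On $I_\tau$ we have $\zeta=1$, so $\T(jq)=jw+(1-j^2)g$. The last term has $L^2$ norm $\ls K\l\|g\|_\infty\ls\mu\fm\tau^\beta$. The symbol of $\T$ equals $1$ for $|k|\ge1/\tau$. Thus \eqref{m2} holds with $\fn$ in place of $\fm$. This is true for every admissible pair, so on $I_\tau$
$$\|g\|_\infty\ls\fn\tau^{\beta-1/2},\qquad\|g_\rho\|_2\ls\fn\tau^{\beta-1},\qquad\|g\|_4\ls\fn .$$
The last bound uses Bernstein's inequality and $\beta>\frac14$. Inserting the first two bounds in $q=w-g+(1-j)g$ gives $m(t_0,\tau)\ls\fn\tau^\beta$.
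\end{proof}

From now on time stays in a bounded interval. Constants may depend on that interval, on $K$ and on $C_0$.

\begin{corollary}\label{cor}
{\rm(i)} For $R\ge\l$, $n(R)\ls R^{2\beta}$. Hence $|\dot z|+Y(q)\ls\l^{-0.002}$ and $|z(t)-z(s)|\ls|t-s|^{0.998}$.

\noindent{\rm(ii)} If $(t,\tau)$ is admissible, then $\|q\|_{L^4(I,L^4)}\ls\tau^{1/4}$ and $\|\N\|_{L^2(I)}\ls\tau^\beta$.

\noindent{\rm(iii)} On a time interval where $\l\le R\le1$, $\Theta+\arg z$ varies by $O(R^{2\beta}+R^{-2}|t-t'|)$ between $t$ and $t'$.
\end{corollary}

\begin{proof}
For (i), use \eqref{m1} with $\s=K^4R^2$ and Lemma \ref{mod}, and note that $|z|^{0.002}z$ is Lipschitz. For (ii), use $q=w-jg$ and step 4 above.

For (iii), the angle $\vartheta=\arg(\nu(v_1+iv_2))$ is well defined where $v\neq e_3$. By \eqref{ode} and \eqref{time},
$$(1-v_3)\vartheta_r=-\im(\bar\nu q),\qquad(1-v_3)(\vartheta_t+A_0)=-\im(\bar\nu\psi).$$
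So $\Theta+\arg z$ is within $O(n(3R))$ of the mean value of $\vartheta$ on $[R,2R]$. After an integration by parts, this mean value has time derivative $O(R^{-2})$.
\end{proof}

\section{The reduced equation}

We introduce the field at scale $\sqrt\tau$ and a weighted H\"older norm of $z$:
$$G(t,\tau)=\frac i{2\tau}\big(jq(t),e^{-r^2/4\tau}\big),\qquad M(t_0,\tau)=\tau^\alpha+\sup_{0\le s<s'\le t_0}\frac{|z(s')-z(s)|}{\Omega(s,s')},$$
$$\Omega(s,s')=\tau^{2/5}(s'-s)^{3/5}\Big(\frac{\tau+t_0-s}\tau\Big)^{9/10}.$$

\begin{proposition}[Reduced equation]\label{red}
Let $t_0$ be bounded away from $0$, let $\tau$ be small, and assume $\l(t_0)\le\tau^{0.9}$. Write $G,M,L$ for $G(t_0,\tau),M(t_0,\tau),L(\tau)$, and $s_0=t_0-\tau^{0.9}$.

\noindent{\rm(i)} There is $f\in\mathbb C$ such that for $0\le t_0-t\le\tau^{0.95}$ and $\tau^{1.15}\le\tau'\le4\tau$,
\be\label{Gf}
G(t,\tau')=f-\int_{s_0}^t\frac{\dot z(s)\,ds}{t-s-i\tau'}+O(\tau^\alpha).
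\ee
If moreover $t_0-t\le4\tau$ and $\tau'\ge\tau/4$, then $|G(t,\tau')-G|\ls M$.

\noindent{\rm(ii)} $M\ls|G|/L+\tau^\alpha$.

\noindent{\rm(iii)} Assume $L^{-A}\le|G|\le L^A$ for a fixed $A$, and set $\fc=G/L$. If $\l\sim\tau|\fc|$ on $[t_1,t_2]\subset[t_0-4\tau,t_0]$, then
$$z(t_2)-z(t_1)=(t_2-t_1)\,\fc+O\Big(\tau|\fc|\frac{\log L}L\Big).$$
\end{proposition}

\begin{proof}
Let $R=\tau^{0.6}$. By Corollary \ref{cor}, on $[s_0,t_0]$ we have $\l\ls\tau^{0.89}$ and
\be\label{sizes}
\l/R+n(6R)\ls\tau^{0.29},\qquad R\,n(6R)+|z_R-z|\ls\tau^{1.19}.
\ee
All time windows used below are admissible, so the integral of $\N$ over a window of length $\s$ is $O(\s^{0.999})$. The H\"older bound of Corollary \ref{cor} shows that
\be\label{triv}
\text{pairs with }s'-s\le\tau^{1.05}\text{ or }t_0-s\ge\tau^{0.95}\text{ contribute }O(\tau^\alpha)\text{ to }M.
\ee
We also use repeatedly that, on an interval $I$,
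\be\label{ibp}
\Big|\int_Ik\,\dot z\Big|\ls\big(\sup_I|k|+|I|\sup_I|k'|\big)\osc_Iz .
\ee

\step1{The total source} Let $\mathsf m(t)=\int W_-q\,r\,dr$. Testing \eqref{jq} against $\chi_R$ gives
$$\mathsf m=(q,\Delta\chi_R)+i\pa_t(jq,\chi_R)+O(\tau^{0.29}\N).$$
By Lemma \ref{mod} and \eqref{sizes}, on $[s_0,t_0]$,
\be\label{charge}
\mathsf m=-2i\dot z+\dot B+O(\tau^{0.29}\N),\qquad|B|\ls\tau^{1.19}.
\ee

\step2{The outer problem} Let $\gamma=\varrho^{-1}\gamma_1(r/\sqrt\varrho)$ with $R^2\le\varrho\le4\tau$. Here $\gamma_1$ is a fixed real radial Schwartz function with $\int\gamma_1r\,dr=1$. Let $\varphi(\s)=e^{i\s\Delta}\gamma$ and $k(\s)=2i\varphi(\s,0)$. We claim that for $0\le t_0-t\le\tau^{0.95}$,
\be\label{outer}
i(jq(t),\gamma)=f-\int_{s_0}^tk(t-s)\big(\dot z+\tfrac i2\dot B\big)(s)\,ds+O(\tau^\alpha),
\ee
with $f$ independent of $t$ and $\gamma$. By Duhamel's formula, the left side equals
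$$i(e^{it\Delta}jq(0),\gamma)+\int_0^t\!\!\int(\SS+jF)(s)\,\varphi(t-s)\,r\,dr\,ds .$$
The first term is $if_0(t_0)+O(\tau^{0.4})$, since $jq(0)\in H^2$. For $\s\ge\varrho$, the explicit kernel gives
$$\varphi=\frac{e^{i\rho/4\s}}{2i\s}\,\mathsf a,\qquad|\mathsf a|\ls1,\qquad|\mathsf a_\rho|\ls\frac\varrho{\s^2},\qquad|\mathsf a-1|\ls\frac\varrho\s\Big(1+\frac\rho\s\Big).$$
For all $\s\ge0$, $|\varphi|\ls(\varrho+\s)^{-1}$ and $|\varphi_\rho|\ls(\varrho+\s)^{-2}$. For $s\le s_0$, set $\s=t_0-s$ and $\varphi_0=e^{i\rho/4\s}/2i\s$. Then
\be\label{phi0}
|\varphi(t-s)-\varphi_0|\ls\frac1\s\min\Big(1,\frac{\tau^{0.95}}\s\Big(1+\frac\rho\s\Big)\Big),
\ee
and the $\rho$ derivative of this difference is $O(\tau^{0.95}\s^{-3})$ for $\rho\ls\s$.

{\it The term $\SS$.} For $s\le s_0$ we replace $\varphi$ by $\varphi_0$. We have $\int|W_-q|(1+r/\sqrt\s)\,r\,dr\ls\N$ and $\|\rho j_\rho q\|_1\ls\s\N$. Bounding the minimum in \eqref{phi0} by the geometric mean, the error is
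$$\ls\sum_{\s\ge\tau^{0.9}}\s^{-0.001}(\tau^{0.95}/\s)^{1/2}\ls\tau^{0.02}.$$
For $s\ge s_0$ we replace $\varphi$ by its value at $r=0$. The error at time $s$ is $O(\N\l(\varrho+t-s)^{-3/2})$, and its integral is $O(\tau^{0.28})$. Then \eqref{charge} gives the integral in \eqref{outer}, up to $O(\tau^{0.28})$.

{\it The term $jF$.} For $s\ge s_0$, the Strichartz estimate for $\varphi$ and Corollary \ref{cor} bound its contribution by $\tau^{0.9(\beta+1/4)}/R\ls\tau^{0.07}$. For $\tau^{0.9}\le\s\le\tau^{0.05}$, we translate $\rho$ by half a period of $e^{i\rho/4(t-s)}$ and use \eqref{m3}. This gives the bound
$$\sum_\s\s^{-0.001}(\s^\beta+\tau/\s)\ls\tau^{0.02}.$$
For $\s\ge\tau^{0.05}$ we replace $\varphi$ by $\varphi_0$. The error is $O(\tau^{0.3})$ from $\rho\le\tau^{-1/2}$, by \eqref{phi0}. It is $O(\tau^{1/8-0.05})$ from $\rho\ge\tau^{-1/2}$, by \eqref{far}.

The terms containing $f_0$ and $\varphi_0$ define $f$, and \eqref{outer} is proved. For the Gaussian with $\varrho=\tau'$ we have $k=(\s-i\tau')^{-1}$, and $B$ contributes $O(\tau^{1.19}/\tau')$. This gives \eqref{Gf}. The second statement of (i) follows from \eqref{Gf} and \eqref{ibp}, since the times $t_0-s\sim\s\ge\tau$ contribute $O(M(\tau/\s)^{1/2})$.

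\step3{The inner problem} Let $t_0-\tau^{0.95}\le t_1<t_2\le t_0$ and $\th=t_2-t_1\ge\tau^{1.05}$. Assume $\l\ge\tau^{1.1}$ on $[t_1,t_2]$. Since $J(y)=\log y^2-1+O(1/y)$ at infinity,
$$(\Delta-V_\l)\big(J(r/\l)\chi_R\big)=\log\frac{R^2}{\l^2}\,\Delta\chi_R-2\gamma+O(\l R^{-3}){\bf 1}_{r\sim R},$$
where $-2\gamma=(\log\frac{r^2}{R^2}-1)\Delta\chi_R+\frac4r\chi_R'$. This $\gamma$ is of the form considered in step 2, with $\varrho=R^2$.

We test \eqref{nls} against $J(r/\l)\chi_R$, integrate in time and use Lemma \ref{mod}. We have $|\dot\l|/\l\ls\tau^{-1.11}$. By \eqref{sizes}, the boundary terms, the term with $\pa_tJ(r/\l)$, and the replacement of $z_R$ by $z$ (after an integration by parts) cost $O(\tau^{1.19}(L+\th\tau^{-1.11}))$. The remaining errors are $O(\th\tau^{0.2})$. Thus
\be\label{inner}
\int_{t_1}^{t_2}\log\frac{R^2}{\l^2}\,\dot z\,dt=\int_{t_1}^{t_2}i(jq,\gamma)\,dt+O(\th\tau^\alpha).
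\ee

\step4{Matching} Let $\Omega=\Omega(t_1,t_2)$ and $\s_1=\tau+t_0-t_1$. Note that $\Omega\ge\th(\s_1/\tau)^{1/2}$. We insert \eqref{outer} in \eqref{inner}. The kernel satisfies $|k|\ls(R^2+\s)^{-1}$, and $k=\s^{-1}+O(R^2\s^{-2})$ for $\s\ge R^2$, with the corresponding bound for $k'$. So $B$ contributes $O(\tau^{1.19}L)$. The part $t-s\le\th$ of the integral of $k\dot z$ equals
$$\int_0^\th k(\s)\big[z(t_2-\s)-z(t_1-\s)\big]d\s=\log\frac\th{R^2}\,\big[z(t_2)-z(t_1)\big]+O(M\Omega).$$
For each fixed $t$, we compare the part $t-s\ge\th$ with the integral in \eqref{Gf} for $G$, using \eqref{ibp} on dyadic intervals. The times $t-s\ls\s_1$ contribute $O(M\Omega/\th)$ to either integral. For $t-s\sim\s\gg\s_1$ the kernels differ by $O(\s_1/\s^2)$, and these times contribute $O(M(\s_1/\tau)^{1/2})$ in total. Hence
$$\int_{t_1}^{t_2}\log\frac\th{\l^2}\,\dot z\,dt=\th G+O(M\Omega).$$
Young's inequality \cite{Y} states that $|\int_{t_1}^{t_2}(f_1-f_1(t_1))\,df_2|\ls\th^{6/5}[f_1]_{C^{3/5}}[f_2]_{C^{3/5}}$. We apply it to $\log\l$ and $z$, and obtain
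\be\label{RE}
\log\frac\th{\l(t_1)^2}\,\big[z(t_2)-z(t_1)\big]=\th G+O\Big(M\Omega+\frac{(M\Omega)^2}{\min_{[t_1,t_2]}\l}\Big).
\ee

\step5{Proof of (ii) and (iii)} Take a pair $s<s'$ not covered by \eqref{triv}, and let $\Omega=\Omega(s,s')$. Then $M\Omega/8\ge\tau^{1.1}$. Between the first and the last time in $[s,s']$ at which $\l\le M\Omega/8$, the increment of $z$ is at most $M\Omega/4$. There remain at most two intervals, on which $\l\ge M\Omega/8$. On each of them we apply \eqref{triv} or \eqref{RE}, where $\log(\th/\l^2)\ge0.7L$. This gives
$$|z(s')-z(s)|\le\Omega\Big(\frac M4+C\frac{|G|+M}L+C\tau^\alpha\Big),$$
and (ii) follows.

In (iii) we have $M\ls|\fc|$. If $\th\le\tau^{1.05}$ the claim follows from this bound. Otherwise use \eqref{RE}, with $\log(\th/\l(t_1)^2)=L+\log(\th/\tau)+O(\log L)$ and $|z(t_2)-z(t_1)|\ls\tau|\fc|(\th/\tau)^{3/5}$.
\end{proof}

\section{Sharp description of the singularity formation}

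By (i) and (ii) of Proposition \ref{red}, if $|G(t,\tau)|\ge\tau^{\alpha/2}$ and $\l\le\tau^{0.9}$ at the times $t$ and $t'$, then
\be\label{crude}
G(t',\tau')=G(t,\tau)\big(1+O(1/L(\tau))\big)\quad\text{for }|t'-t|\le4\tau,\ \tfrac\tau2\le\tau'\le\tau .
\ee
Here the proposition is applied at the later of the two times.

\subsection{Passing near zero}

\begin{proposition}\label{pass}
Fix $A$ and let $\tau$ be small. Let $I$ be a compact subinterval of the life span, away from $0$, and let $t_*$ be a minimum point of $\l$ on $I$. Set $\fc(\th)=G(t_*,\th)/L(\th)$. Assume that
$$[t_*-\tfrac\tau4,t_*]\subset I\subset[t_*-\tau,t_*+\tau],\quad L(\tau)^{-A}\le|G(t_*,\tau)|\le L(\tau)^A,\quad\l(t_*)\le\tau|\fc(\tau)|.$$
Let $\ell_*=L(\tau)G(t_*,\tau)$ and $\iota=\log L(\tau)/L(\tau)$. Let $\th_*$ be the largest $\th\le\tau$ such that $\l(t_*)=\th|\fc(\th)|$. Then
\be\label{cth}
\fc(\th)=\ell_*L(\th)^{-2}(1+O(\iota))\qquad\text{for }\th_*\le\th\le\tau .
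\ee
For $t\in I$ and $\th=\max(|t-t_*|,\th_*)$,
\be\label{line}
z(t)=z(t_*)+\frac{\ell_*}{L(\th)^2}\big(t-t_*+O(\iota\,\th)\big).
\ee
\end{proposition}

\begin{proof}
We iterate \eqref{crude} as $\th$ decreases from $\tau$. As long as $\l(t_*)\le\th|\fc(\th)|$, we get $L(\th)^{-A'}\le|G(t_*,\th)|\le L(\th)^{A'}$ with $A'=A+C$. So $\th_*>0$ exists, and Proposition \ref{red} applies at each scale $\th\in[\th_*,\tau]$ and each time of $I$ within $\th$ of $t_*$. Below, $L=L(\th)$.

\step1{Straight motion} Let
$$\mathsf e(\th)=\sup_{t\in I,\ |t-t_*|\le\th}\frac{|z(t)-z(t_*)-(t-t_*)\fc(\th)|}{\th|\fc(\th)|}.$$
We show that $\mathsf e(\th)\ls\log L/L$. On the interval in question $\l\ls\th|\fc|$, by Proposition \ref{red}(ii). If $\th\le16\th_*$, the minimality of $\l(t_*)$ gives $\l\gtrsim\th|\fc|$, and Proposition \ref{red}(iii) proves the claim.

Let $\th>16\th_*$ and assume $\mathsf e(\th/2)\le\frac1{10}$. Then $\l(t_*)\le\th|\fc|/15$. At the times $t_*\pm\th/2$, if they lie in $I$, the component of $z$ along $\pm\fc$ is therefore at least $\th|\fc|/4$. By Proposition \ref{red}(iii) and continuity, it stays above $\th|\fc|/5$ up to $t_*\pm\th$ or the end of $I$. So (iii) applies on these two intervals, and $\mathsf e(\th)\le\frac23\mathsf e(\th/2)+C\log L/L$. The claim follows by induction.

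\step2{The law of $G$} Let $\th\ge\th_*$ with $\th L^4\le\tau/4$. By \eqref{Gf},
$$G(t_*,\tfrac\th2)-G(t_*,\th)=-\int_0^{\th^{0.9}}k(\s)\,\dot z(t_*-\s)\,d\s+O(\th^\alpha),\quad k=\frac1{\s-i\th/2}-\frac1{\s-i\th}.$$
We have $\int_0^\infty k=\log2$ and $|k'|\ls\th(\th+\s)^{-3}$. Put $y(\s)=z(t_*)-z(t_*-\s)-\s\fc(\th)$. Step 1 and \eqref{crude} give $|y|\ls(\th+\s)|\fc|\log L/L$ for $\s\le\th L^4$. For larger $\s$, Proposition \ref{red}(ii) gives $|y|\ls\s|\fc|(\s/\th)^{1/2}$. An integration by parts yields
$$G(t_*,\tfrac\th2)=G(t_*,\th)\Big(1-\frac{\log2}L+O\Big(\frac{\log L}{L^2}\Big)\Big).$$
Since $L(\th/2)=L+\log2$, the product $LG$ changes by a factor $1+O(\log L/L^2)$ at each step. These errors sum to $O(\iota)$. The $O(\log L(\tau))$ scales with $\th L^4>\tau/4$ contribute $O(\iota)$ by \eqref{crude}. This proves \eqref{cth}, and \eqref{line} follows from step 1.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

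We set $z(T)=0$. For fixed $\tau$, \eqref{jq} shows that $|\pa_tG|\ls_\tau1+\N$. So $G$ extends continuously to $t=T$, and Proposition \ref{red} holds with $t_0=T$.

Suppose first that $|G(T,\tau)|\le\tau^{\alpha/2}$ for all small $\tau$. Then $\l(T-\tau)\ls\tau M(T,\tau)\ls\tau^{1+\alpha/2}$, which is case (ii).

Otherwise $|G(T,\tau)|>\tau^{\alpha/2}$ for some arbitrarily small $\tau$. By \eqref{crude} this inequality propagates to all smaller scales, and $L^{-A}\le|G(T,\tau)|\le L^A$ for some $A$ and all small $\tau$. We apply Proposition \ref{pass} on $[T-\tau/2,t_+]$ and let $t_+\uparrow T$. Then $t_*\to T$ and $\th_*\to0$, so
$$z(T-\th)=-L(\tau)G(T,\tau)\frac\th{L(\th)^2}\Big(1+O\Big(\frac{\log L(\tau)}{L(\tau)}\Big)\Big),\qquad0<\th\le\frac\tau2 .$$
This holds for every small $\tau$. Hence $L(\tau)G(T,\tau)$ has a limit $\ell\neq0$, and
\be\label{asym}
z(t)=-\ell\,\frac{T-t}{L(T-t)^2}\Big(1+O\Big(\frac{\log L(T-t)}{L(T-t)}\Big)\Big).
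\ee
This is case (i) with $\kappa=|\ell|$. The phase $\Theta$ converges by Corollary \ref{cor}(iii). \qed

\section{Rotational instability}

We now prove Theorem \ref{th2}. The reference solution satisfies \eqref{asym}. We choose $\tau$ small, and then a neighbourhood $\OO$ depending on $\tau$. We require that $C_0$ is bounded on $\OO$ independently of $\tau$, that all solutions exist on $[0,T-\tau^3]$, and that their $z$, $\Theta$ and $G(\cdot,2\tau)$ are within $\tau^4$ of the reference ones on this interval. We write $o(1)$ for quantities which tend to $0$ with $\tau$, uniformly on $\OO$. Constants may depend on $\ell$.

\step1{The trajectory} Let $I=[T-\tau,t_+]$, where $t_+\in[T-\tau^3,T+\tau]$ is in the life span. Then $\l(t_*)\ls\tau^3$, so $t_*\ge T-\tau/4$. By \eqref{crude}, $L(2\tau)G(t_*,2\tau)=\ell+o(1)$. Thus Proposition \ref{pass} applies at the scale $2\tau$, with $\ell_*=\ell+o(1)$. Taking $t=T-\tau^3$ in \eqref{line} gives $|t_*-T|+\th_*\ls\tau^{2.5}$.

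If the solution blows up at a time $T'\le T+\tau$, we let $t_+\uparrow T'$. Then $T'=T+O(\tau^{2.5})$, and \eqref{line} holds with $t_*=T'$, $\th_*=0$ and $z(t_*)=0$. The blow up is slow by Theorem \ref{th1}. We set $t_\times=T'$ and $d=0$.

Otherwise we take $t_+=T+\tau$. Since $|z|$ is minimal at $t_*$, \eqref{line} for $|t-t_*|\le\th_*$ forces $\re(\bar\ell z(t_*))=o(\l(t_*))$. So $\re(\bar\ell z)$ changes sign on $I$, and all its zeros are within $o(\th_*)$ of $t_*$. We let $t_\times$ be such a zero; it is unique by step 2. We set $d=\im(\bar\ell z(t_\times))/\kappa\ne0$.

In both cases let $\th=\th(t)=|t-t_*|+\th_*$ and $L=L(\th)$. As $|d|\sim\th_*/L(\th_*)^2$, \eqref{line} becomes
\be\label{zlaw}
z(t)=\frac\ell\kappa(1+o(1))\left[\frac{\kappa\,(t-t_\times)}{\log^2(|t-t_\times|+|d|)}+id\right],\qquad\l\sim\frac\th{L^2}.
\ee
By Corollary \ref{cor}(iii), $\Theta+\arg z$ stays within $o(1)$ of its limit at $T$ for the reference solution. This proves \eqref{law}. When $d\neq0$, the argument of the bracket changes by $-\pi\operatorname{sign}d+o(1)$ across $I$. So (ii) and (iii) hold, and it remains to prove (i).

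\step2{Pointwise bounds before the bounce} We show that
\be\label{point}
Y_1\ls\frac\l\th,\qquad\dot z=\frac{\ell+o(1)}{L^2}\qquad\text{for }T-\tau^2\le t<t_*+\th_* .
\ee
In particular the zero $t_\times$ is unique.

Consider two solutions with $|\delta z|\le\l/10$ on $[t_1,t]$. We have $|\delta V_\l|\ls\omega^2|\delta z|/\l$ and $Y^*(\omega^2q)\ls Y_1$. Proposition \ref{lin}, \eqref{dpot} and \eqref{crit} give, on $[t_1,t]$,
\be\label{diff}
\|\delta q\|_S\ls\|\delta q(t_1)\|_2+\Big\|\frac{\delta z}\l Y_1'\Big\|_{L^2}+\Big\|\frac{\delta z}\l(\N+\N')\|q'\|_4\Big\|_{L^{4/3}} .
\ee
We apply this, with $t_1=0$, to a solution and its time translate, and let the shift tend to zero. We have $\l\gtrsim\th/(1+L)^2$ on $[0,t_*+\th_*)$. Using Corollary \ref{cor} on the dyadic blocks of $\th$, we get $\|q_t\|_2\ls\th^{-0.505}$.

Since $V_\l\ge0$, we have $\|q\|_\infty^2\ls\e\|Hq\|_2$ and $\|q\|_4^4\ls\e^3\|Hq\|_2$. Then \eqref{nls} and \eqref{pot} give $\|Hq\|_2\ls\th^{-0.51}$ and $\N\ls\th^{-0.26}$.

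With $\Lambda=2r\omega$, the operator $H$ factorizes as
$$Hq=-\Lambda\,\pa_r\big(\Lambda^{-1}A^*q\big),\qquad A^*q=\frac{\pa_r(r\Lambda q)}{r\Lambda},\qquad A^*J(r/\l)=\frac\Lambda\l .$$
Integrating from $r=\l$ gives $A^*q=c\Lambda/\l+O(\|Hq\|_2)$ pointwise, for some $c=c(t)$. A second integration, from $r=0$, gives
$$q=cJ(r/\l)+O(r\,\th^{-0.51}).$$
Corollary \ref{cor} at $r\sim\l$ gives $|c|\ls\th^{-0.01}$.

Now let $t\ge T-\tau^{3/2}$ and $R=\th^{0.6}$. Then $(q,\Delta\chi_R)=2c+O(\th^{0.09})$. The infinitesimal form of \eqref{dnu} gives
$$|\dot z_R-\dot z|\ls|\dot z|\frac{\l^2}{R^2}+R\|q_t\|_2+\frac{|\dot z|}\l R\,n(6R)\ls\th^{0.09}.$$
Together with Lemma \ref{mod} and the definitions of $Y_1$ and $G$, this yields
$$\dot z=ic+O(\th^{0.05}),\qquad Y_1\ls|c|+\th^{0.3},$$
$$G(t,\th^{1.1})=ic\,\big(0.9L+O(\log L)\big)+O(\th^{0.04}).$$
By \eqref{cth} and \eqref{crude}, $G(t,\th)=(\ell+o(1))/L$. Applying \eqref{crude} $O(L)$ times gives $|G(t,\th^{1.1})|\ls1/L$. Hence $|c|+|\dot z|+Y_1\ls L^{-2}$.

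Next, \eqref{Gf} at the scale $\th$ gives
$$0.9L\,\dot z(t)=G(t,\th)-\int_{\th^{1.1}}^\th\dot z(t-\s)\frac{d\s}\s+O\Big(\frac{\log L}{L^2}\Big).$$
So the bounded function $y=L^2\dot z-\ell$ satisfies $|y(t)|\le\frac18\sup_{[t-\th,t]}|y|+o(1)$. For $t\ge T-\tau^2$ we can iterate this a number of times which tends to infinity as $\tau\to0$. This proves \eqref{point}.

\step3{Injectivity} Let $t_1=T-\tau^2$. We show that two solutions from $\OO$ with the same $q(t_1)$, $t_\times$ and $d$ coincide. By \eqref{zlaw}, $\delta z=o(\l)$ on $[t_1,t_\times)$. Cut this interval into consecutive blocks $I_n$, with $\th\sim\th_n=2^{-n}\tau^2$ on $I_n$ and $|I_n|\ls\th_n$. There are finitely many blocks if $d\ne0$. Let $D_n=\sup_{I_n}|\delta z|$ and $P_n=\|\delta q\|_{S(I_0\cup\dots\cup I_n)}$. By \eqref{diff}, \eqref{point} and Corollary \ref{cor},
\be\label{Pn}
P_n\ls\sum_{k\le n}\th_k^{-1/2}D_k .
\ee

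On $I_n$, let $\tilde z$ be the mean value of $z_R$ over $\th_n^{0.7}\le R\le\th_n^{0.6}$ for the measure $dR/R$. The mean value of $(\delta q,\Delta\chi_R)$ has the form $\int\Xi\,\pa_x\delta q\,dx$, with $\|\Xi\|_{H^1(dx)}\ls L^{-1/2}$. It is therefore $O(L^{-1/2}N(\delta q))$.

At these radii $|\nu|\ls\th_n^{0.29}$, and $|\delta\nu|\ls\th_n^{-0.7}D_n+P_n$ by \eqref{dnu}. Taking differences in the terms of \eqref{ER} bounds $|\delta\mathcal E_R|$ by $(\N+\N')\sup|\delta\nu|$ plus $\th_n^{0.29}$ times the right side of \eqref{dpot}. Using \eqref{dnu} once more,
$$\int_{I_n}|\delta\mathcal E_R|\,dt+\sup_{I_n}|\delta(\tilde z-z)|\ls\th_n^{0.1}\big(\th_n^{1/2}P_n+D_n\big).$$
With Lemma \ref{mod} and \eqref{Pn}, we obtain
$$\osc_{I_n}\delta z\le o(1)\big(\th_n^{1/2}P_n+D_n\big)\le o(1)\sum_{k\le n}2^{(k-n)/2}D_k .$$
By induction, $\inf_{I_n}|\delta z|\ge0.9D_n$ and $D_{n+1}\ge0.9D_n$. So $|\delta z|\ge0.9^{n+1}|\delta z(t_1)|$ on $I_n$. If $d\ne0$, then $\delta z(t_\times)=0$. If $d=0$, then $D_n\ls2^{-n}$. In both cases $\delta z(t_1)=0$, and the solutions coincide.

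\step4{The chart} At data with $d\ne0$, the pair $(t_\times,d)$ is continuous by continuous dependence and the uniqueness of $t_\times$. Consider data with $d=0$ and blow up time $T'$, and take $s<T'$ close to $T'$. For nearby data $|z(s)|$ is small, so \eqref{zlaw} shows that $|t_\times-s|+|d|$ is small. Thus $(t_\times,d)$ is continuous on $\OO$.

By the local theory, $(q(t_1),z(t_1))$ are coordinates on $\OO$. For fixed $q(t_1)$, the map $z(t_1)\mapsto(t_\times,d)$ is continuous and injective on an open subset of the plane. It therefore has local degree $\pm1$. The degree on a small disc is stable under small changes of $q(t_1)$ and of the target point. Hence the continuous injection
$$\OO\to\D\times\mathbb R^2,\qquad u_0\mapsto(q(t_1),t_\times,d),$$
is open. This proves (i) and completes the proof of Theorem \ref{th2}. \qed

\section*{Appendix A: Proof of Lemma \ref{rec}}

By scaling we take $\l=1$. Let $\xi=\nu-\nu_z$ and $h=h[|q|+|q'|]$. For the statements about a single map, take $q'=q$.

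\step1{The region $r\sim1$} On $[\frac13,3]$, the solution of \eqref{ode} depends smoothly on $q\in L^1$ and on its value at $r=1$. For $q=0$, the conditions \eqref{scale} and \eqref{defz} determine this value in a nondegenerate way. By the implicit function theorem, $(\xi,v_3-Q_3(\cdot/|z|))$ is a smooth function of $(q,z)$, and it vanishes for $q=0$. It is thus $O(\|q\|_{L^1})$, and its difference is $O(\|\delta q\|_{L^1}+|\delta z|(\|q\|_{L^1}+\|q'\|_{L^1}))$, with norms on $[\frac13,3]$.

\step2{The regions $r\ge2$ and $r\le\frac12$} As long as $|\nu|\le0.9$, $v_3=\mp(1-|\nu|^2)^{1/2}$ is a smooth function of $\nu$, and
$$(r\nu)_r=(1+v_3)\nu-v_3rq,\qquad(\nu/r)_r=-(1-v_3)\nu/r^2-v_3q/r .$$
Let $p=|\nu|+|\nu'|+|\nu_z|$ and $\Gamma=p^2/r+p(|q|+|q'|)$. Then $\int\Gamma\,dr\ls1$, since the energy is bounded. Using $|\delta\nu_z|\ls|\delta z||\nu_z|$, we get for $r\ge2$
$$|(r\xi)_r|\ls\Gamma\,r|\xi|+r|q|,$$
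$$|(r\delta\xi)_r|\ls\Gamma\,r|\delta\xi|+r|\delta q|+|\delta z|\,r\big(|q|+|q'|+\Gamma(|\xi|+|\xi'|)\big).$$
For $r\le\frac12$ the same inequalities hold with the weight $r$ replaced by $1/r$. Gronwall's lemma, started from step 1, gives $|\xi|\ls r\,h[q]$ and \eqref{dnu}. Since $r\,h\ls\e$, the condition $|\nu|\le0.9$ persists.

\step3{The potentials} We deduce that $|\nu|\ls r(\omega+h)$ and
$$|v_3-Q_3|\ls r^2(\omega+h)h,\qquad|\delta(v_3-Q_3)|\ls r^2(\omega+h)\big(h[\delta q]+|\delta z|h\big).$$
With \eqref{ode} and $r\pa_ra=-2b$, this gives
$$|b|+|\U-a|+|r\pa_r\U|\ls(\omega+h+|q|)(h+|q|),$$
$$|\delta b|+|\delta(\V-a)|\ls(\omega+h+|q|+|q'|)\big(|\delta q|+h[\delta q]+|\delta z|(h+|q|+|q'|)\big).$$
Hardy's inequality gives $\|a\|_2\ls\|b\|_2$ and $\|\delta a\|_2\ls\|\delta b\|_2$. So \eqref{pot} and \eqref{dpot} follow from \eqref{hardy}. Finally $|a|\ls r^{-2}\|b\|_1\ls r^{-2}$, which gives $|\U|\ls r^{-2}$. \qed

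\section*{Appendix B: Proof of Proposition \ref{lin}}

In the variable $x$ we have $H=e^{-2x}(D_x^2+U)$, with $U=r^2V_\l=4/(1+\l^{-2}e^{2x})$. Let $B$ be a large universal constant, and split
$$f=f^\flat+f^\sharp,\qquad f^\sharp=\Pi(D_x)f,\qquad\Pi(\xi)=\frac{\xi^2}{\xi^2+B^2}.$$
The norms of $\pa_xf^\flat$ and $f^\sharp$ in $L^2(dx)$ are $\ls N(f)$, and $U\ge2$ for $r\le\l$. Hence $|f^\flat(r)|\ls N(f)\log^{1/2}(2r/\l)$ for $r\ge\l$, and $Y(f)\ls N(f)$.

\step1{Morawetz estimate} The time independent operator
$$\mathcal Mf=e^{-x}\arctan\Big(\frac{D_x}B\Big)e^xf=\frac1{2i}\,{\rm p.v.}\!\int e^{-B|y|+y}f(x+y)\frac{dy}y$$
is self-adjoint on $L^2(r\,dr)$. Its kernel is the Hilbert kernel near $y=0$ and decays exponentially. So it is bounded on $L^2$, on $L^4$ and for the norm $N$, uniformly in $\l$. We have
$$\frac d{dt}(\mathcal Mf,f)=-2\im\int\mathcal Mf\;\overline{(D_x^2+U)f}\,dx+2\re(\mathcal Mf,-iF).$$
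Let $\tilde f$ be the unitary Fourier transform of $f$ in $x$, and $\mathcal Q=\int\Pi|\tilde f|^2d\xi$. The symbol of $\mathcal M$ is $\arctan((\xi-i)/B)$. So the term with $D_x^2$ equals
$$\frac12\int\xi^2\log\frac{\xi^2+(B+1)^2}{\xi^2+(B-1)^2}\,|\tilde f|^2d\xi\ \gtrsim\ B\mathcal Q .$$
After symmetrization, the term with $U$ equals
$$\frac12\iint e^{-B|y|}\,\frac{U(x)e^y-U(x+y)e^{-y}}y\,\re\big(f(x+y)\bar f(x)\big)\,dx\,dy .$$
The logarithmic derivative of $e^{-2x}U$ lies in $[-4,-2]$. Hence the quotient is between $ce^{-C|y|}U(x)$ and $Ce^{C|y|}U(x)$. Also $2\re(f(x+y)\bar f(x))\ge|f(x)|^2-|f(x+y)-f(x)|^2$. So this term is at least $cB^{-1}\int U|f|^2dx-CB^{-1}\mathcal Q$.

For $B$ large the sum of the two terms is $\gtrsim N(f)^2$. Together with the mass identity, this gives
$$\|f\|_{L^\infty L^2}^2+\|N(f)\|_{L^2}^2\ls\|f(t_0)\|_2^2+\|f\|_S\|F\|_{S^*}.$$

\step2{Strichartz estimates} For the first piece, $\|f^\flat\|_4^4\ls\|f^\flat\|_2^2\|\nabla f^\flat\|_2^2\ls\|f\|_2^2N(f)^2$ and $r|f^\flat|\ls\|f\|_2$. For the second, let $H_\infty=-\Delta+4/r^2$ and $\Pi_2=\Pi(D_x+2i)$. Then
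$$(i\pa_t-H_\infty)f^\sharp=r^{-2}g+\Pi F,\qquad g=(\Pi_2-\Pi)D_x^2f-4f^\sharp+\Pi_2(Uf).$$
The symbol of $(\Pi_2-\Pi)D_x^2$ is $O(\xi^2\langle\xi\rangle^{-3})$. So $\|g/r\|_2=\|g\|_{L^2(dx)}\ls N(f)$. The operator $\Pi$ is bounded on $L^2$, $L^{4/3}$ and $r^{-1}L^2$, and $\|rF\|_2\ls Y^*(F)$.

The operator $H_\infty$ is the free Laplacian in angular momentum $2$. Its free waves $\varphi$ satisfy
$$\|\varphi\|_{L^4L^4}+\|\varphi/r\|_{L^2L^2}+\|r^{1/2}\varphi\|_{L^4L^\infty}\ls\|\varphi(0)\|_2 .$$
The second bound is the smoothing estimate of \cite{BPST}. The third follows, as in \cite{KTV}, from the $TT^*$ argument and the bound $|trr'|^{-1/2}$ for the Bessel kernel. By duality and the Christ--Kiselev lemma \cite{CK},
$$\|f^\sharp\|_{L^4L^4}+\|r^{1/2}f^\sharp\|_{L^4L^\infty}\ls\|f(t_0)\|_2+\|N(f)\|_{L^2}+\|F\|_{S^*}.$$
We combine this with step 1 and absorb $\|f\|_S$, which is finite on compact time intervals. The proposition follows. \qed

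\end{document}
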